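\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\roman*)},topsep=2pt,itemsep=0pt}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\full}[1]{[\![#1]\!]}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{mytheorem}{Theorem}
\newtheorem{mycorollary}[mytheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{myquestion}{Question}

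\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE \textbf{Finitely presented simple quotients\\[4pt] of hyperbolic groups}}\\[18pt]
\begin{minipage}{0.8\textwidth}
{\small \textbf{Abstract.} We prove that every nonelementary hyperbolic group has an infinite finitely presented simple quotient. If the hyperbolic group has no nontrivial finite normal subgroup, then the quotient map can be made injective on any given finite set, so the group is a limit of finitely presented simple groups. The quotients are relatives of Thompson's group $V$. They are $\frac{3}{2}$-generated, and they can be chosen to contain any given hyperbolic group. The proof deforms the boundary action of a Dehn filling so that the filled relator acts nontrivially, with small support.\par}
\end{minipage}
\end{center}

\section{Introduction}

Many theorems about generation are theorems about quotients. A group is $2$-generated when it is a quotient of the free group of rank two, and a perfect group is $(2,3)$-generated when it is a nontrivial quotient of the modular group. From this point of view, the basic problem is to decide which groups map onto simple groups of a given kind. For finite simple groups, the model result is the following theorem of Everitt \cite{Everitt}, which had been conjectured by Higman.

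\begin{theorem*}
Every finitely generated nonelementary Fuchsian group maps onto all but finitely many alternating groups.
\end{theorem*}

Thompson's group $V$ and its relatives are finitely presented infinite analogues of the alternating groups, and there is now a parallel theory of their generation. Donoven and Harper \cite{DH} proved that the groups $V_n$, $V_n'$ and $mV$ are \emph{$\frac32$-generated}: each nontrivial element belongs to a generating pair. Bleak, Elliott and Hyde \cite{BEH} showed that all finitely generated simple \emph{vigorous} groups of homeomorphisms of Cantor space are $2$-generated (see Section~\ref{ss:full} for the definition). Bleak, Donoven, Harper and Hyde \cite{BDHH} then showed that these groups are $\frac32$-generated, and that they have generating pairs of prescribed finite orders.

These results give epimorphisms from free products of cyclic groups, where the images of the generators can be chosen independently. This paper is about what happens when the generators must satisfy further relations. A natural class of sources is that of the nonelementary hyperbolic groups, which includes the groups in Everitt's theorem, random groups, and many groups with Kazhdan's property~(T).

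Neither the finite simple groups nor $V$ can be expected to serve as targets for the whole class. If every infinite hyperbolic group had a nontrivial finite quotient, then every hyperbolic group would be residually finite \cite{KW}, and counterexamples to the latter have recently been announced (see \cite{nonsofic}). Every Kazhdan subgroup of $V$ is finite \cite{Farley}. Small cancellation theory does give infinite simple quotients, including Tarski monsters \cite{Olshanskii}, but these are limits of infinite chains of proper quotients and so are not finitely presented. Our main result is that finitely presented ones always exist.

\begin{mytheorem}\label{thm:main}
Every nonelementary hyperbolic group has an infinite finitely presented simple quotient. This quotient can be chosen to be vigorous, and hence $\frac32$-generated.
\end{mytheorem}

As far as we know, no such result was previously available for hyperbolic groups in general. In fact, there are enough of these quotients to separate points. Call a subgroup of a hyperbolic group \emph{suitable} if it is nonelementary and normalises no nontrivial finite subgroup.

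\begin{mytheorem}\label{thm:residual}
Let $\Gamma$ be a nonelementary hyperbolic group with no nontrivial finite normal subgroup. Let $M \subseteq \Gamma$ be finite and let $H_1,\dots,H_k \leq \Gamma$ be suitable. Then there is an epimorphism from $\Gamma$ to an infinite finitely presented simple vigorous group that is injective on $M$ and surjective on each $H_i$.
\end{mytheorem}

The closest earlier work is that of Belk, Bleak, Matucci and Zaremsky \cite{BBMZ}, who proved that every hyperbolic group \emph{embeds} in a finitely presented simple group. This is a case of the Boone--Higman conjecture, a proof of which has since been announced \cite{OpenAI}. Embedding theorems give no control over the generators of the simple group. Using one of the main theorems of \cite{BBMZ}, we show that the two requirements can be met at once.

\begin{mytheorem}\label{thm:embed}
Let $\Gamma$ be a nonelementary hyperbolic group and let $\Gamma_0$ be any hyperbolic group. Then $\Gamma$ has an infinite finitely presented simple quotient that contains $\Gamma_0$.
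\end{mytheorem}

Theorem~\ref{thm:residual} has the following consequences.

\begin{mycorollary}\label{cor:main} \quad
\begin{enumerate}
\item Any finitely many nonelementary hyperbolic groups have a common infinite finitely presented simple quotient.
\item Given finitely many noncommuting pairs in a nonelementary torsion-free hyperbolic group, there is an infinite finitely presented simple quotient in which all of them become generating pairs.
\item Every nonelementary hyperbolic group with no nontrivial finite normal subgroup is a limit of finitely presented simple groups in the space of marked groups.
\end{enumerate}
\end{mycorollary}

Finitely presented simple groups are isolated in the space of marked groups. De Cornulier, Guyot and Pitsch \cite{CGP} asked whether every hyperbolic group is a limit of isolated groups, and (iii) answers this positively for those with no nontrivial finite normal subgroup. We do not settle the remaining case.

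The proof runs as follows. We choose $u \in \Gamma$ and a large integer $n$, and form the Dehn filling $\Lambda = \Gamma/\ncl{u^n}$. This acts on a Cantor space of horofunctions, which we code in the manner of Coornaert and Papadopoulos \cite{CP} (see also \cite{BBMZ}). We then deform the action so that the relators of $\Gamma$ still hold, but $u^n$ acts on a small set as a homeomorphism of our choosing. The deformation is the main new idea. It was suggested by the wreath-like quotients of hyperbolic groups due to Chifan, Ioana, Osin and Sun \cite{CIOS}, although those quotients map onto a Dehn filling, whereas ours are simple.

To identify the image of the deformed action we follow the strategy of \cite{DH}. Generators for a local subgroup are placed side by side in a single element, the local subgroup is recovered by conjugation, and from it one obtains all three-cycles. The deformation is mild enough for the image to be contracting in the sense of \cite{BBMZ}, and this leads to a finite presentation.

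Section~\ref{s:prelims} contains preliminaries, and Section~\ref{s:generators} gives the criterion for generation. The theorems are proved in Section~\ref{s:proofs}, and Section~\ref{s:questions} lists some open questions.

\section{Preliminaries}\label{s:prelims}

Maps act on the left and $[a,b]=aba^{-1}b^{-1}$. The derived subgroup of $G$ is $G'$.

\subsection{Full groups}\label{ss:full}

Let $X$ be a Cantor space and $H \leq \Homeo(X)$. For a clopen set $U$, let $H_U$ be the subgroup of $H$ fixing $X \setminus U$ pointwise, and write $H_U'=(H_U)'$. A map from a clopen subset of $X$ to $X$ is \emph{piecewise $H$} if near each point it agrees with an element of $H$. An injective map of this kind is an \emph{$H$-embedding}. The piecewise $H$ homeomorphisms of $X$ form a group $\full{H}$, and $H$ is \emph{full} if $H=\full{H}$.

We say that $H$ is \emph{flexible} if for all proper nonempty clopen sets $A,B$ there is $h \in H$ with $hA \subseteq B$. It is \emph{vigorous} if $H_U$ is flexible on $U$ for every nonempty clopen set $U$.

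Let $e_1,\dots,e_k$ be $H$-embeddings of one nonempty clopen set, with disjoint images. Each $\pi \in S_k$ defines an element of $\full{H}$ that sends $e_i(x)$ to $e_{\pi(i)}(x)$ and fixes all other points. We use cycle notation for these elements, and we refer to $(e_1\ e_2)$ as a \emph{transposition} and to $(e_1\ e_2\ e_3)$ as a \emph{three-cycle}.

The following is proved in \cite{BEH}.

\begin{theorem}\label{thm:simple}
If $F \leq \Homeo(X)$ is full and flexible, then $F'$ is an infinite simple group.
\end{theorem}

The next three lemmas are standard, but we include the short proofs.

\begin{lemma}\label{lem:full}
Let $F \leq \Homeo(X)$ be full and flexible, and let $U$ be a nonempty clopen set.
\begin{enumerate}
\item $F_U$ is full and flexible on $U$, and $F_U'$ is generated by the three-cycles in $F_U$.
\item $F=F'F_U$.
\item $F'$ is vigorous.
\item Every flexible subgroup of $F$ that contains $F_U'$ contains $F'$.
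\end{enumerate}
\end{lemma}

\begin{proof}
Let $A,B$ be proper nonempty clopen subsets of $U$. If $B \not\subseteq A$, then a transposition in $F_U$ moves $A$ into $B \setminus A$. Otherwise, one transposition moves $A$ into $U \setminus A$ and a second moves the image into $B$. The three-cycles in $F_U$ generate a nontrivial normal subgroup of $F_U$ inside $F_U'$, so Theorem~\ref{thm:simple} gives (i).

Let $1 \neq f \in F$. Choose a nonempty clopen set $A$ with $A \cap fA=\emptyset$ and $A \cup fA \neq X$, and let $t=(\mathrm{id}_A\ \ f|_A)$. Both $t$ and $tf$ fix a nonempty clopen set pointwise, so both are conjugate into $F_U$. This gives (ii).

For (iii), let $A,B$ be as above and let $f \in F_U$ move $A$ into $B$. By (ii), applied to $F_U$, we have $f=f_1f_2$ with $f_1 \in F_U'$ and $f_2 \in F_{U \setminus A}$. Then $f_1A \subseteq B$.

Finally, by conjugation, a subgroup as in (iv) contains $F_W'$ for every proper clopen set $W$. These subgroups generate a nontrivial normal subgroup of $F'$.
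\end{proof}

Write $[A]=[B]$ if some $F$-embedding maps the clopen set $A$ onto $B$.

\begin{lemma}\label{lem:classes}
Let $F$ be full and flexible. The classes of nonempty clopen sets form an abelian group under disjoint union, and every nonempty clopen set has a proper subset in each class.
\end{lemma}

\begin{proof}
Cutting a nonempty clopen set in two and using flexibility, we see that it has an $F$-embedding onto a proper subset of any given nonempty clopen set. Hence any two classes have disjoint representatives, and the classes form a commutative semigroup in which $a+x=b$ is always solvable. Such a semigroup is a group.
\end{proof}

\begin{lemma}\label{lem:commutator}
Let $K,L \leq \Homeo(X)$, where $K \neq 1$ and $L$ normalises $K$. Then $L_U' \leq K$ for some nonempty clopen set $U$ all of whose points are moved by an element of $K$.
\end{lemma}

\begin{proof}
Choose $k \in K$ and $U$ with $U \cap kU=\emptyset$. For $a,b \in L_U$, the element $[a,k] \in K$ is the product of $a$ and a homeomorphism supported in $kU$. Hence $[a,b]=[[a,k],b] \in K$.
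\end{proof}

\subsection{Finite presentations}\label{ss:fp}

For a finite directed graph $\Delta$, let $\Sigma_\Delta$ be the space of infinite directed paths. The \emph{cone} $C_\alpha$ of a finite path $\alpha$ consists of the paths $\alpha\omega$ that begin with $\alpha$. If $\alpha$ and $\beta$ end at the same vertex, then $\alpha\omega \mapsto \beta\omega$ is a \emph{prefix replacement} $C_\alpha \to C_\beta$.

Suppose that $\Sigma_\Delta$ has no isolated points, and that $f$ is a homeomorphism that maps $C_\alpha$ into a cone. The \emph{local action} $f|_\alpha$ is defined by $f(\alpha\omega)=\beta\, f|_\alpha(\omega)$, where $\beta$ is the longest common prefix of $f(C_\alpha)$.

The following is the theorem of Belk, Bleak, Matucci and Zaremsky that full contracting rational similarity groups are finitely presented \cite[Theorem~B]{BBMZ}, in the case of an irreducible graph.

\begin{theorem}\label{thm:bbmz}
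Let $\Delta$ be strongly connected and not a cycle, let $W \subseteq \Sigma_\Delta$ be nonempty and clopen, and let $G \leq \Homeo(W)$ be full. Assume that
\begin{enumerate}
\item every prefix replacement between cones properly contained in $W$ extends to an element of $G$
\item there is a finite set of maps that, for each $g \in G$, contains $g|_\alpha$ for all but finitely many paths $\alpha$ with $C_\alpha \subseteq W$.
\end{enumerate}
Then $G$ is finitely presented.
\end{theorem}

We need to pass from a full group to its derived subgroup, which may have infinite index.

\begin{lemma}\label{lem:derived}
Let $F \leq \Homeo(X)$ be full and flexible. If $F_U$ is finitely presented for every proper nonempty clopen set $U$, then $F'$ is finitely presented.
\end{lemma}

\begin{proof}
Call a nonempty clopen set \emph{null} if its class is zero in the group of Lemma~\ref{lem:classes}. Let $P$ be the set of pairs $(U_1,U_2)$ of disjoint null sets with $U_1 \cup U_2 \neq X$, ordered by inclusion in both coordinates.

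We claim that the order complex of $P$ is contractible. Let $Q \subseteq P$ be finite. The sets occurring in $Q$ generate a finite partition of $X$. In each part $A$, choose disjoint null sets $A_1,A_2$ with $A_1 \cup A_2 \neq A$, and let $W_i$ be the union of the sets $A_i$. Then $(W_1,W_2) \in P$, and
\[
\varphi(U_1,U_2)=(U_1 \cap W_1,\ U_2 \cap W_2)
\]
defines an order-preserving map $Q \to P$ with $\varphi(q) \leq q$ and $\varphi(q) \leq (W_1,W_2)$. So the inclusion of $Q$ in $P$ is null-homotopic, and the claim follows.

A finite chain in $P$ cuts $X$ into at least three nonempty pieces: the two sets in the least pair, the nonempty differences between consecutive sets, and the complement of the union of the greatest pair. The last piece has class $[X]$ and the others are null. Since $F$ is full, the $F$-orbit of the chain is determined by its length and by which differences are empty. So there are finitely many orbits of simplices in each dimension.

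The stabiliser of the chain in $F$ is the direct product of the groups $F_A$, as $A$ runs over the pieces. By Lemma~\ref{lem:full}(ii), each factor maps onto $F/F'$. Hence $F'$ has the same orbits as $F$, and the stabiliser in $F'$ projects onto the product of any two factors. A subgroup of a finite direct product of finitely presented groups with this property is finitely presented \cite[Theorem~A]{BHMS}.

Thus $F'$ acts on a simply connected complex with finitely presented cell stabilisers and finitely many orbits of cells in dimensions at most two. By Brown's criterion \cite{Brown}, $F'$ is finitely presented.
\end{proof}

A continuous map $\sigma\colon X \to X$ is \emph{expansive} if there is a finite clopen partition of $X$ such that distinct points have distinct forward itineraries.

\begin{proposition}\label{prop:fp}
Let $F \leq \Homeo(X)$ be full and flexible, and let $\sigma\colon X \to X$ be expansive and piecewise $F$. Assume that there is a finite set $\N \subseteq \Homeo(X)$ such that, for all $f \in F \cup \N$ and $x \in X$,
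\begin{equation}\label{eq:contract}
\sigma^j f=\nu\,\sigma^i \quad \text{near $x$, for some $\nu \in \N$, $i \geq 1$ and $j \geq 0$.}
\end{equation}
Then $F_U'$ is finitely presented for every nonempty clopen set $U$.
\end{proposition}

\begin{proof}
Itineraries identify $X$ with a one-sided subshift, and $\sigma$ with the shift. Since $\sigma$ is an open map, this subshift has finite type \cite{Parry}. Indeed, the image under $\sigma$ of each one-letter cylinder is clopen, so for some $m$, whether a letter may be prefixed to $x \in X$ depends only on the first $m$ letters of $x$. After recoding, we may assume that $X=\Sigma_\Delta$, where every vertex of $\Delta$ has an outgoing edge. All prefix replacements are piecewise $F$.

Let $f \in F \cup \N$. By \eqref{eq:contract} and compactness, there is a length $m_f$ such that on each cone of that length we have $\sigma^jf=\nu\sigma^i$ for some $\nu \in \N$ and $1 \leq i<m_f$, and $f$ maps the cone into a cone of length $j+1$. If $|\alpha| \geq m_f$, it follows that $f|_\alpha=\nu|_{\alpha'}$, where $\alpha'$ is obtained from $\alpha$ by deleting the first $i$ edges. By induction on $|\alpha|$, the local action $f|_\alpha$ lies in the finite set of local actions $\nu|_\beta$ with $\nu \in \N$ and $|\beta|<\max_{\mu \in \N} m_\mu$.

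Let $\Delta_0$ be a strongly connected component of $\Delta$ with no edges leaving it. Then $\Sigma_{\Delta_0}$ is a nonempty clopen subset of $X$, so $\Delta_0$ is not a cycle. For each nonempty clopen $W \subseteq \Sigma_{\Delta_0}$, we have just verified condition (ii) of Theorem~\ref{thm:bbmz} for $F_W$. Condition (i) holds because $[C_\alpha]=[C_\beta]$ implies $[W \setminus C_\alpha]=[W \setminus C_\beta]$, by Lemma~\ref{lem:classes}. So $F_W$ is finitely presented. By flexibility, the same is true for every proper nonempty clopen set $W \subseteq X$. Now apply Lemma~\ref{lem:derived} to $F_U$.
\end{proof}

\subsection{Hyperbolic groups}\label{ss:hyperbolic}

The following results are due to Olshanskii \cite{Olshanskii} (see also \cite[Theorem~1]{Minasyan}).

\begin{theorem}\label{thm:olshanskii}
Let $\Gamma$ be a nonelementary hyperbolic group with no nontrivial finite normal subgroup.
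\begin{enumerate}
\item Every suitable subgroup contains infinitely many pairwise noncommensurable elements $u$ of infinite order such that $\langle u \rangle$ is a maximal virtually cyclic subgroup of $\Gamma$.
\item Given a finite set $M$ and finitely many suitable subgroups, there is an epimorphism from $\Gamma$ to a nonelementary hyperbolic group with no nontrivial finite normal subgroup that is injective on $M$ and surjective on each of the subgroups.
\end{enumerate}
\end{theorem}

Here $\Gamma'$ is itself suitable: it is an infinite normal subgroup, so it is nonelementary, and the largest finite subgroup that it normalises is normal in $\Gamma$. For $u$ as in (i), the group $\Gamma$ is hyperbolic relative to $\langle u \rangle$ \cite[Corollary~1.7]{OsinElementary}.

Now let $\Gamma$ be nonelementary hyperbolic, and hyperbolic relative to an infinite cyclic subgroup $\langle u \rangle$. Fix a finite symmetric generating set $S$ containing $u$. For $n \geq 1$, write
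\[
\Lambda=\Gamma/\ncl{u^n} \quad\text{and}\quad E=\langle u \rangle \leq \Lambda.
\]
We use the same symbol for an element of $\Gamma$ and its image in $\Lambda$.

The \emph{coned-off Cayley graph} $\K$ has vertex set $\Lambda \sqcup \Lambda/E$, and $g \in \Lambda$ is adjacent to the \emph{cone vertex} $gE$ and to $gs$ for each $s \in S$. It is connected and locally finite, and $\Lambda$ acts on it by left multiplication. Let $d$ be its path metric. For $k \in \Z/n\Z$, let $\|k\|$ be the least absolute value of a representative. The \emph{angle} between the neighbours $gu^i$ and $gu^j$ of $gE$ is $\|i-j\|$.

A geodesic triangle is \emph{$\delta$-thin} if points on two sides $[w,x]$ and $[w,y]$ are within $\delta$ of each other whenever their distances from $w$ are equal and at most the Gromov product $(x|y)_w$. We need Osin's Dehn filling theorem, with constants that are independent of $n$.

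\begin{theorem}\label{thm:osin}
There are positive integers $\delta$ and $D$ such that the following hold for all sufficiently large $n$:
\begin{enumerate}
\item $\Lambda$ is infinite and $|E|=n$
\item geodesic triangles in $\K$ are $\delta$-thin
\item if two neighbours of a cone vertex $v$ are joined by a path of length $m$ that avoids $v$, then the angle between them is at most $Dm$.
\end{enumerate}
Moreover, each finite subset of $\Gamma$ maps injectively to $\Lambda$ for all sufficiently large $n$.
\end{theorem}

Part (i) and the last statement are in \cite[Section~1]{OsinFilling}. In the proof of the filling theorem (see \cite[Lemma~5.3]{OsinFilling}), Osin shows that a fixed finite relative presentation of $\Gamma$ yields relative presentations of all sufficiently deep fillings that satisfy one and the same linear isoperimetric inequality. Parts (ii) and (iii) are the usual consequences of such an inequality \cite[Theorem~2.53 and Lemma~2.27]{OsinMemoir}. The constants depend only on the inequality and the relative presentation, and in (iii) the two neighbours span an isolated $E$-component of a cycle of length at most $m+1$.

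We use (iii) only through the next lemma. A geodesic that ends at a cone vertex $v$ \emph{enters} $v$ at its penultimate vertex. Put $\Theta=D(8\delta+2)$.

\begin{lemma}\label{lem:angle}
Let $v$ be a cone vertex, and let $x$ and $y$ be vertices, possibly equal, that are joined by a geodesic avoiding $v$. Then any geodesics from $x$ and $y$ to $v$ enter $v$ at neighbours whose angle is at most $\Theta$.
\end{lemma}

\begin{proof}
Let $p$ be the geodesic avoiding $v$. Let $x'$ be the vertex of the given geodesic $[x,v]$ at distance $\min\{\delta+1,d(x,v)\}$ from $v$, and define $y'$ likewise. If $(x|y)_v \geq \delta+1$, then $d(x',y') \leq \delta$, and a geodesic from $x'$ to $y'$ avoids $v$. Otherwise, each of $x'$ and $y'$ is joined to $p$ by a path of length at most $\delta$ that avoids $v$, and the two endpoints on $p$ are at most $4\delta+2$ apart. In both cases, the entry vertices are joined by a path of length at most $8\delta+2$ that avoids $v$.
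\end{proof}

\section{Generating Sets}\label{s:generators}

The following criterion will identify the image of our homomorphism. It plays the part of the generating sets built from a local subgroup in \cite[Section~3]{DH}. Its hypotheses prescribe the elements of $H$ only on one clopen set, and they allow arbitrary behaviour on a nowhere dense set.

\begin{proposition}\label{prop:generation}
Let $L,H \leq \Homeo(X)$ be flexible, with $L$ full. Let $C$ be a proper nonempty clopen set, and let $a_1,\dots,a_r$ generate $L_C'$. Assume that
\begin{enumerate}
\item each $a_i$ agrees on $C$ with an element of $H$
\item some nontrivial element of $H$ fixes a nonempty clopen set pointwise
\item for each $h \in H$, the points near which $h$ agrees with an element of $L$ are dense.
\end{enumerate}
Then $H$ contains $\full{H}'$, and it contains $L_U'$ for some nonempty clopen set $U$.
\end{proposition}

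\begin{proof}
By (ii) and flexibility, $H_C \neq 1$. An element of $H$ that agrees with $a_i$ on $C$ conjugates $H_C$ in the same way that $a_i$ does, so $L_C'$ normalises $H_C$. By Lemma~\ref{lem:commutator}, there is a nonempty clopen set $U \subseteq C$ such that $H_C$ contains the derived subgroup of $(L_C')_U$. Since $(L_C')_U$ contains the perfect group $L_U'$, we obtain $L_U' \leq H$.

Let $F=\full{H}$. By parts (i) and (iv) of Lemma~\ref{lem:full}, it remains to show that $H$ contains each three-cycle $(e_1\ e_2\ e_3) \in F_U$. We may assume that $e_1$ is the inclusion of a clopen set $A \subseteq U$. A clopen partition of $A$ writes this three-cycle as a product of three-cycles with smaller domains. So, by compactness, it suffices to fix $x \in A$ and to find a neighbourhood of $x$ such that, for each clopen subset $B$ of it, the three-cycle with domain $B$ lies in $H$.

Choose $h_1,h_2,h_3 \in H$ that agree with $e_1,e_2,e_3$ on a clopen neighbourhood $A_0 \subseteq A$ of $x$. By (iii), there is a nonempty clopen set $R \subseteq A_0 \setminus \{x\}$ on which each $h_i$ agrees with an element of $L$. Let $B \subseteq A_0 \setminus R$ be nonempty and clopen, and choose $L$-embeddings $a,b\colon B \to R$ with disjoint images.

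The nine maps $h_i|_B$, $h_ia$ and $h_ib$ have disjoint images in $U$. The three-cycle $(\mathrm{id}_B\ \ a\ \ b)$ lies in $L_U' \leq H$, so conjugating by $h_i$ gives
\[
(h_i|_B\ \ h_ia\ \ h_ib) \in H \qquad (i=1,2,3).
\]
The six maps $h_ia$ and $h_ib$ are $L$-embeddings, so all three-cycles on them also lie in $L_U' \leq H$. Together, these three-cycles generate the alternating group on the nine maps, which contains $(h_1|_B\ \ h_2|_B\ \ h_3|_B)$.
\end{proof}

\section{Proofs}\label{s:proofs}

We will deduce Theorems~\ref{thm:main}--\ref{thm:embed} from the following result.

\begin{theorem}\label{thm:technical}
Let $\Gamma$ be a perfect nonelementary hyperbolic group that is hyperbolic relative to an infinite cyclic subgroup $\langle u \rangle$, and let $M \subseteq \Gamma$ be finite. For all sufficiently large $n$, there is an epimorphism, injective on $M$, from $\Gamma$ to an infinite finitely presented simple vigorous group that contains $\Gamma/\ncl{u^n}$.
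\end{theorem}

The construction is easiest to see when there are no relators.

\begin{example}
Let $\Gamma$ be free on $u$ and $s$, so that $\Lambda=C_n * \Z$ acts on the Cantor space $X$ of infinite reduced words. Partition $X$ into $n$ clopen sets according to the power of $u$, possibly trivial, with which a word begins. These sets are permuted cyclically by $u$. Let $\tau$ be any homeomorphism supported in one of them, and define $\rho(s)=s$ and $\rho(u)=\tau u$. Then
\[
\rho(u^n)=\prod_{k=0}^{n-1} u^k\tau u^{-k},
\]
so $\rho(u^n)$ acts as a copy of $\tau$ on each of the $n$ sets.

Think of a point of $X$ as a ray in $\K$, seen by an observer at the identity. As the observer walks round a cone vertex, the part of the ray beyond that vertex is changed by $\tau$ once in each circuit. For a general group $\Gamma$, the observer can also circle a cone vertex at a great distance. We will therefore apply $\tau$ beyond a cone vertex whenever the angle at which the observer's ray enters it passes through $n/2$. A short loop cannot wind round a cone vertex, so the relators of $\Gamma$ will still hold.
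\end{example}

We adopt the notation of Section~\ref{ss:hyperbolic} and write $v_0$ for the cone vertex $E$. Fix a finite presentation of $\Gamma$ on $S$ that includes the relators $ss^{-1}$. Let $\ell \geq 2$ bound the lengths of the relators and the word lengths of the elements of $M^{-1}M$. Take $n$ large enough that Theorem~\ref{thm:osin} applies, that $M$ maps injectively to $\Lambda$, and that
\[
n>100\,\ell\,\Theta.
\]
This is possible because $\Theta$ does not depend on $n$.

\subsection{A space of horofunctions}\label{ss:space}

We consider integer-valued functions on the vertices of $\K$ up to additive constants. Normalising them to vanish at $1$, we give them the topology of pointwise convergence. For a cone vertex $w$, let $d_w=d(\,\cdot\,,w)$. Let $X$ be the set of limits of sequences $(d_{w_k})$, where the $w_k$ are distinct cone vertices.

The space $X$ is nonempty, compact, metrisable and totally disconnected, and $\Lambda$ acts on it by $(\gamma h)(x)=h(\gamma^{-1}x)$. On any given finite set, each $h \in X$ agrees with $d_w$ for some cone vertices $w$ that are arbitrarily far away.

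Let $h \in X$, or let $h=d_w$. A neighbour $x'$ of a vertex $x$ is \emph{descending} if $h(x')=h(x)-1$. Every vertex, except $w$ when $h=d_w$, has a descending neighbour, and we single one out as its \emph{parent}. Fix an ordering $s_1,\dots,s_m$ of $S$. The parent of $x \in \Lambda$ is the first descending neighbour in the list $xs_1,\dots,xs_m,xE$. The descending neighbours of a cone vertex have pairwise angles at most $\Theta$, by Lemma~\ref{lem:angle}. So there is a unique one, $g$, such that they all lie in $\{g,gu,\dots,gu^\Theta\}$, and this is the parent.

This rule is $\Lambda$-equivariant and depends only on the set of descending neighbours. The \emph{$h$-ray} from $x$ is the geodesic obtained by repeatedly passing to the parent. Two $h$-rays that meet coincide from then on.

For $g \in \Lambda$, define the clopen set
\[
X_g=\{h \in X \mid \text{the parent of $gE$ is $g$}\}.
\]
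Then $\gamma X_g=X_{\gamma g}$. For each cone vertex $v$, the $n$ sets $X_g$ with $g \in v$ partition $X$. They are translates of each other, so they are nonempty.

For $g \in \Lambda$ and a vertex $x \neq v=gE$, define $\theta_g(x) \in \Z/n\Z$ by requiring that the $d_v$-ray from $x$ enters $v$ at $gu^{\theta_g(x)}$. Then $\theta_{\gamma g}(\gamma x)=\theta_g(x)$ and $\theta_g(gu^k)=k$. By Lemma~\ref{lem:angle},
\begin{equation}\label{eq:lipschitz}
\|\theta_g(x)-\theta_g(y)\| \leq \Theta \quad \text{if some geodesic from $x$ to $y$ avoids $gE$.}
\end{equation}

The first lemma says that, seen from a large angle, all points of $X_g$ look the same as far as $gE$.

\begin{lemma}\label{lem:bottleneck}
Let $v=gE$, let $h \in X_g$, and let $x \neq v$ satisfy $\|\theta_g(x)\|>\Theta$. Then $h(x)=h(v)+d(x,v)$, and the $h$-ray from $x$ begins with the $d_v$-ray from $x$ to $v$.
\end{lemma}

\begin{proof}
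Choose $w \neq v$ such that $h$ agrees with $d_w$ on the ball of radius $d(x,v)+1$ about $v$. Some geodesic from $w$ enters $v$ at $g$, so by Lemma~\ref{lem:angle}, every geodesic from $x$ to $w$ passes through $v$. This gives the formula for $h(x)$. If $x' \neq v$ lies on a geodesic from $x$ to $v$, then every geodesic from $x'$ to $w$ also passes through $v$. Hence $x'$ has the same descending neighbours for $h$ as for $d_v$, and so the same parent.
\end{proof}

\begin{lemma}\label{lem:fellow}
Let $h \in X$, let $x,y$ be vertices, and let $k \leq h(x)-d(x,y)$. The vertices of the $h$-rays from $x$ and $y$ at which $h$ takes the value $k$ are within $\delta$ of each other.
\end{lemma}

\begin{proof}
Choose a distant $w$ such that $h$ agrees with $d_w$ on the relevant segments. These segments extend to geodesics $[x,w]$ and $[y,w]$. The two vertices are at the same distance from $w$, and this distance is at most $d(x,w)-d(x,y) \leq (x|y)_w$.
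\end{proof}

For $h \in X$, let $1=y_0(h),y_1(h),y_2(h),\dots$ be the elements of $\Lambda$ on the $h$-ray from $1$, in order. The \emph{first step} of $h$ is the segment of this ray from $1$ to $y_1(h)$. It is either an edge $(1,s)$ with $s \in S$, or a path $(1,v_0,e)$ with $e \in E$. Define
\[
\sigma\colon X \to X, \qquad \sigma h=y_1(h)^{-1}h.
\]
Then $\sigma^ih=y_i(h)^{-1}h$.

\begin{lemma}\label{lem:expansive}
The map $\sigma$ is piecewise $\Lambda$ and expansive.
\end{lemma}

\begin{proof}
Partition $X$ according to the restriction of $h$ to the ball of radius $\delta+2$ about $1$. This restriction determines the first step, so $\sigma$ is piecewise $\Lambda$.

If $h$ and $h'$ have the same itinerary, then they have the same ray from $1$ and, once normalised, they agree on its $\delta$-neighbourhood. By Lemma~\ref{lem:fellow}, the $h$-ray from any vertex $x$ reaches a vertex $x'$ in this neighbourhood. Hence
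\[
h(x)=h(x')+d(x,x')=h'(x')+d(x,x') \geq h'(x).
\]
By symmetry, $h=h'$.
\end{proof}

Now define the proper nonempty clopen set
\[
C=\bigcup_{\|k\|>2\Theta} X_{u^k}.
\]
Call $\gamma \in \Lambda$ \emph{straight} if there is a single path from $1$ to $\gamma$ with which the $h$-ray from $1$ begins for every $h \in \gamma C$.

\begin{lemma}\label{lem:flexible} \quad
\begin{enumerate}
\item Every nonempty open subset of $X$ contains $\gamma C$ for some straight $\gamma$. In particular, $X$ is a Cantor space.
\item Let $H \leq \Homeo(X)$. Assume that each straight $\gamma$ agrees on $C$ with an element of $H$, and that some element of $H$ maps $X_e$ to $X_{ue}$ for all $e \in E$. Then $H$ is flexible. In particular, $\Lambda$ is flexible.
\item If $\gamma \in \Lambda$ satisfies $\gamma X_e=X_e$ for all $e \in E$, then $\gamma=1$. In particular, $\Lambda$ acts faithfully.
\end{enumerate}
\end{lemma}

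\begin{proof}
Let $O$ be nonempty and open. There is a ball $B$ about $1$ and a cone vertex $v \notin B$ such that $O$ contains every $h \in X$ that agrees with $d_v$ on $B$. Let $\gamma$ be the vertex at which the $d_v$-ray from $1$ enters $v$. If $h \in \gamma C$, then $h \in X_g$ for some $g \in v$ with $\|\theta_g(1)\|>2\Theta$. By \eqref{eq:lipschitz}, $\|\theta_g(x)\|>\Theta$ for all $x \in B$. Lemma~\ref{lem:bottleneck} now shows that $h \in O$ and that $\gamma$ is straight. Since $C$ has more than one point, $X$ has no isolated points. This proves (i).

In (ii), the group $H$ can move $C$ into any nonempty open set, by (i). A power of the given element moves $X \setminus C$ into $C$, so $H$ can move $X \setminus C$ into any nonempty open set too. Let $A,B$ be proper nonempty clopen sets. If $k \in H$ moves $X \setminus C$ into $X \setminus A$, then $k^{-1}A \subseteq C$, and $C$ can be moved into $B$.

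Part (iii) is clear if $\gamma \in E$, so suppose that $v=\gamma E \neq v_0$. By hypothesis, the sets $X_g$ with $g \in v$ are the same as the sets $X_e$ with $e \in E$. Let $e$ be the parent of $v_0$ for $d_v$. By Lemma~\ref{lem:bottleneck}, $X_g \subseteq X_e$ for every $g \in v$ with $\|\theta_g(v_0)\|>\Theta$. There is more than one such $g$, which is a contradiction.
\end{proof}

From now on, $L=\full{\Lambda}$. This group is full and flexible.

\subsection{Deforming the action}\label{ss:deform}

Fix $\tau \in L$ such that $\tau^3=1$ and $\tau$ is supported in $X_1$. We will specify $\tau$ in Section~\ref{ss:end}. For $g \in \Lambda$, the element $\tau_g=g\tau g^{-1}$ is supported in $X_g$. Consider the two arcs
\[
I_0=\{k \mid \tfrac14 n<k<\tfrac12 n\} \quad\text{and}\quad I_1=\{k \mid \tfrac12 n \leq k<\tfrac34 n\}
\]
in $\Z/n\Z$. For $g,y,z \in \Lambda$, define
\[
\varepsilon_g(y,z)=\begin{cases} j-i & \text{if $\theta_g(y) \in I_i$ and $\theta_g(z) \in I_j$,}\\ 0 & \text{if $\theta_g(y)$ or $\theta_g(z)$ lies outside $I_0 \cup I_1$.}\end{cases}
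\]
We say that $g$ \emph{separates} $y$ and $z$ if $\varepsilon_g(y,z) \neq 0$. In that case, for $h \in X_g$, Lemma~\ref{lem:bottleneck} shows that the $h$-rays from $y$ and $z$ enter $gE$ at different vertices. Therefore,
\begin{equation}\label{eq:meet}
\text{if $g$ separates $y,z$ and $h \in X_g$, then the $h$-rays from $y,z$ first meet at $gE$.}
\end{equation}

Fix $y$ and $z$. By \eqref{eq:meet}, the sets $X_g$, for $g$ separating $y$ and $z$, are pairwise disjoint. Moreover, their diameters tend to zero. To see this, let $B$ be a finite set of vertices and fix geodesics from $y$ to the vertices of $B$. For all but finitely many separating $g$, these geodesics avoid $gE$, so $\|\theta_g(x)\|>\frac14 n-\Theta>\Theta$ for all $x \in B$. By Lemma~\ref{lem:bottleneck}, all elements of $X_g$ then agree on $B$.

Consequently, for any set $\V$ of cone vertices, we may define a homeomorphism
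\[
T_\V(y,z)=\prod_{g \,:\, gE \in \V} \tau_g^{\varepsilon_g(y,z)}.
\]
It acts as $\tau_g^{\pm1}$ on $X_g$ for each separating $g$ with $gE \in \V$, and it fixes all other points. When $\V$ is the set of all cone vertices, we simply write $T(y,z)$. Note that
\begin{equation}\label{eq:equivariant}
T(z,y)=T(y,z)^{-1} \quad\text{and}\quad \gamma\, T(y,z)\,\gamma^{-1}=T(\gamma y,\gamma z) \quad \text{for $\gamma \in \Lambda$.}
\end{equation}

A finite set $Z \subseteq \Lambda$ is \emph{narrow} at the cone vertex $gE$ if $\|\theta_g(y)-\theta_g(z)\|<\frac18 n$ for all $y,z \in Z$. This does not depend on the choice of $g$ in its coset. The next lemma is the heart of the construction.

\begin{lemma}\label{lem:cocycle}
Assume that $Z$ is narrow at every vertex in $\V$. Then the maps $T_\V(y,z)$ with $y,z \in Z$ commute, have order dividing three, and satisfy
\[
T_\V(x,y)\,T_\V(y,z)=T_\V(x,z) \quad \text{for all $x,y,z \in Z$.}
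\]
\end{lemma}

\begin{proof}
Let $\mathcal{A}$ be the set of $g$ that separate two elements of $Z$ and satisfy $gE \in \V$. If $g \in \mathcal{A}$, then $\theta_g(Z)$ meets both $I_0$ and $I_1$, so narrowness gives $\theta_g(Z) \subseteq I_0 \cup I_1$. Hence
\[
\varepsilon_g(x,y)+\varepsilon_g(y,z)=\varepsilon_g(x,z) \quad \text{for all $x,y,z \in Z$.}
\]
Furthermore, if $h \in X_g$, then by Lemma~\ref{lem:bottleneck} the $h$-rays from all the elements of $Z$ pass through $gE$, and they do not all enter it at the same vertex. So $gE$ is the first vertex common to all these rays, and $h$ determines $g$. Thus the sets $X_g$ with $g \in \mathcal{A}$ are pairwise disjoint. Each $T_\V(y,z)$ acts on $X_g$ as $\tau_g^{\varepsilon_g(y,z)}$ and is trivial outside the union of these sets. The result follows.
\end{proof}

\begin{lemma}\label{lem:pieces}
If $y \in E$ and $z \in \Lambda$, then $T_\V(y,z)$ maps $X_e$ to itself for each $e \in E$.
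\end{lemma}

\begin{proof}
It suffices to show that if $g$ separates $y$ and $z$, then $X_g \subseteq X_e$ for some $e \in E$. This is trivial if $g \in E$. Otherwise, since $v_0$ is adjacent to $y$, we have $\|\theta_g(v_0)\|>\frac14 n-\Theta>\Theta$. By Lemma~\ref{lem:bottleneck}, the parent of $v_0$ is the same for all $h \in X_g$.
\end{proof}

We can now define the deformed action. For $s \in S$, let
\[
\rho(s)=T(1,s)\,s \in \Homeo(X).
\]
For $s_1,\dots,s_k \in S$ and $z_i=s_1\cdots s_i \in \Lambda$, equation \eqref{eq:equivariant} gives
\begin{equation}\label{eq:product}
\rho(s_1)\cdots\rho(s_k)=T(1,z_1)\,T(z_1,z_2)\cdots T(z_{k-1},z_k)\,z_k.
\end{equation}

\begin{proposition}\label{prop:hom}
The map $\rho$ extends to a homomorphism $\Gamma \to \Homeo(X)$, and this is injective on $M$.
\end{proposition}

\begin{proof}
Suppose that $k \leq \ell$ in \eqref{eq:product}. The edges joining consecutive elements of $Z=\{1,z_1,\dots,z_k\}$ avoid all cone vertices, so by \eqref{eq:lipschitz}, each set $\theta_g(Z)$ has diameter at most $\ell\Theta<\frac18 n$. Thus $Z$ is narrow at every cone vertex, and Lemma~\ref{lem:cocycle} gives
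\[
\rho(s_1)\cdots\rho(s_k)=T(1,z_k)\,z_k.
\]
For a relator of $\Gamma$ we have $z_k=1$, so the right side is the identity. Hence $\rho$ extends to $\Gamma$.

If $\gamma \in M^{-1}M$ and $\rho(\gamma)=1$, then $\gamma$ acts on $X$ as $T(1,\gamma)^{-1}$. By Lemmas~\ref{lem:pieces} and~\ref{lem:flexible}(iii), $\gamma$ is trivial in $\Lambda$, and hence in $\Gamma$.
\end{proof}

Write $H=\rho(\Gamma)$. The word $u^n$ is too long for the previous argument, and we now compute its effect. Regard $E$ as a cycle with edges $(y,yu)$. Each $e \in E$ separates the endpoints of exactly one of these edges, which we call the edge \emph{opposite} $e$. Let $e_0 \in E$ be the element whose opposite edge is $(1,u)$.

\begin{proposition}\label{prop:image} \quad
\begin{enumerate}
\item $\rho(u^n)$ agrees with $\tau_{e_0}$ on $X_{e_0}$.
\item On the set of points with a given first step, $\sigma$ agrees with a single element of $H$.
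\item Each straight $\gamma \in \Lambda$ agrees on $C$ with an element of $H$, and $H$ is flexible.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\V$ be the set of cone vertices other than $v_0$. Any two elements of $E$ are joined by a geodesic that avoids $\V$, so $E$ is narrow at every vertex in $\V$.

Let $e,y \in E$. By Lemma~\ref{lem:pieces}, both $T(y,yu)$ and $T_\V(y,yu)$ preserve $X_e$. If $(y,yu)$ is not opposite $e$, then they agree on $X_e$. If it is opposite $e$, then on $X_e$ we have $T(y,yu)=\tau_e$ and $T_\V(y,yu)=1$, since the sets $X_g$ for separating $g$ are disjoint. So, by Lemma~\ref{lem:cocycle}, if $y_0,\dots,y_k$ is a path in the cycle $E$ that does not use the edge opposite $e$, then
\begin{equation}\label{eq:cycle}
T(y_0,y_1)\cdots T(y_{k-1},y_k)=T_\V(y_0,y_k) \quad \text{on $X_e$.}
\end{equation}

By \eqref{eq:product} and \eqref{eq:cycle}, on $X_{e_0}$ we have
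\[
\rho(u^n)=T(1,u)\,T(u,u^2)\cdots T(u^{n-1},1)=\tau_{e_0}\,T_\V(u,1)=\tau_{e_0}.
\]
This proves (i).

Suppose that the first step of $h$ is $(1,s)$. The $h$-rays from $1$ and $s$ first meet at $s$, which is not a cone vertex, so $T(1,s)h=h$ by \eqref{eq:meet}. Hence $\rho(s)\sigma h=h$.

Now suppose that the first step is $(1,v_0,e)$, so that $h \in X_e$. Choose $k \in \Z$, depending only on $e$, such that $u^k=e$ and the path $1,u^{\pm1},\dots,u^k$ does not use the edge opposite $e$. By \eqref{eq:product} and \eqref{eq:cycle}, $\rho(u^k)\sigma h=T_\V(1,e)h$. The $h$-rays from $1$ and $e$ first meet at $e$, so this equals $h$, by \eqref{eq:meet} again. This proves (ii).

If $\gamma$ is straight, then for some $j$, the map $\gamma^{-1}$ agrees on $\gamma C$ with $\sigma^j$, and all points of $\gamma C$ have the same first $j$ steps. By (ii), $\gamma^{-1}$ agrees on $\gamma C$ with an element of $H$, which gives the first claim in (iii). By Lemma~\ref{lem:pieces}, $\rho(u)$ maps $X_e$ to $X_{ue}$ for all $e \in E$. So $H$ is flexible, by Lemma~\ref{lem:flexible}(ii).
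\end{proof}

\subsection{Contraction}\label{ss:contraction}

Let $\widehat{H}$ be the group generated by $\Lambda$ and all the maps $T(y,z)$, so that $H \leq \widehat{H}$. Let $B$ be the finite symmetric set $\{z \in \Lambda \mid d(1,z) \leq \delta+1\}$, with a fixed ordering, and define the finite set
\[
\N=\Big\{ \beta\prod_{z \in B} T(1,z)^{m_z} \ \Big|\ \beta \in B,\ m_z \in \{0,1,2\} \Big\} \subseteq \widehat{H}.
\]

\begin{proposition}\label{prop:contract}
Condition \eqref{eq:contract} holds for all $f \in \full{\widehat{H}}$ at every point of $X$. Consequently, $\full{H}'$ and $L_C'$ are finitely presented.
\end{proposition}

\begin{proof}
Fix $h \in X$. For $y,z \in \Lambda$, write $y \sim z$ if the $h$-rays from $y$ and $z$ meet. This is an equivalence relation.

If $y \sim z$, then the first meeting point and its parent are the same for all points of $X$ near $h$. By \eqref{eq:meet}, at most one separating $g$ is relevant near $h$. So near $h$, the map $T(y,z)$ is the identity or a single $\tau_g^{\pm1}$, and hence it agrees with an element of $\Lambda$. If $y \not\sim z$, then \eqref{eq:meet} shows that $h \notin X_g$ for all separating $g$, so $T(y,z)$ fixes $h$.

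Define $t(y,z)$ to be the germ of $T(y,z)$ at $h$ if $y \not\sim z$, and the identity germ at $h$ if $y \sim z$. We claim that these germs commute, have order dividing three, and satisfy
\begin{equation}\label{eq:germs}
t(x,y)\,t(y,z)=t(x,z).
\end{equation}
Let $Z \subseteq \Lambda$ be finite. By \eqref{eq:lipschitz}, $Z$ is narrow at all but finitely many cone vertices. So there is a cofinite set $\V$ of cone vertices at which $Z$ is narrow, and at which no two $h$-rays from $Z$ first meet.

For $y,z \in Z$, the germ of $T_\V(y,z)$ at $h$ is $t(y,z)$. Indeed, if $y \sim z$, then the only relevant factor has been omitted, and if $y \not\sim z$, then the finitely many omitted factors are supported in closed sets that miss $h$. The claim now follows from Lemma~\ref{lem:cocycle}. In particular, $t(y,z)$ depends only on the classes of $y$ and $z$.

Let $f \in \full{\widehat{H}}$. The germ of $f$ at $h$ has the form
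\begin{equation}\label{eq:normal}
\gamma\; t(p_1,q_1)\cdots t(p_m,q_m)
\end{equation}
for some $\gamma,p_k,q_k \in \Lambda$. This follows by induction on the length of a word in the generators of $\widehat{H}$. For the inductive step, the germ of a generator at $\gamma h$ is either the germ of an element of $\Lambda$, or the germ of some $T(y,z)$ where the $\gamma h$-rays from $y$ and $z$ do not meet. In the second case, $T(y,z)\gamma=\gamma\,T(\gamma^{-1}y,\gamma^{-1}z)$ and $\gamma^{-1}y \not\sim \gamma^{-1}z$.

Write $y_i=y_i(h)$ and take $i \geq 1$ large. By Lemma~\ref{lem:fellow}, the $h$-ray from each of $p_k$, $q_k$ and $\gamma^{-1}$ contains an element of $y_iB$. By \eqref{eq:germs}, the product of the germs $t(p_k,q_k)$ therefore equals $\prod_{z \in B}t(y_i,y_iz)^{m_z}$ for some $m_z \in \{0,1,2\}$, where we take $m_z=0$ if $y_iz \sim y_i$. By \eqref{eq:equivariant} and \eqref{eq:normal},
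\[
f=\gamma\, y_i\Big(\prod_{z \in B}T(1,z)^{m_z}\Big)y_i^{-1} \quad \text{near $h$.}
\]
The elements of $\Lambda$ on the $h$-ray from $\gamma^{-1}$ are the elements $\gamma^{-1}y_j(\gamma h)$. So for some $j$, the element $\beta=y_j(\gamma h)^{-1}\gamma y_i$ lies in $B$. Now $\sigma^i=y_i^{-1}$ near $h$, and $\sigma^j=y_j(\gamma h)^{-1}$ near $fh=\gamma h$. Hence
\[
\sigma^jf=\beta\Big(\prod_{z \in B}T(1,z)^{m_z}\Big)\sigma^i \quad \text{near $h$,}
\]
which is \eqref{eq:contract}.

The groups $\full{H}$ and $L$ are full, flexible and contained in $\full{\widehat{H}}$. By Lemma~\ref{lem:expansive} and Proposition~\ref{prop:image}(ii), the map $\sigma$ is expansive, piecewise $H$ and piecewise $L$. So Proposition~\ref{prop:fp} applies to both groups.
\end{proof}

\subsection{Completing the proofs}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
By Proposition~\ref{prop:contract}, applied with $\tau=1$, the group $L_C'$ is finitely generated. So, by Lemma~\ref{lem:full}(i), it is generated by finitely many three-cycles $a_1,\dots,a_r$. By Lemma~\ref{lem:flexible}(i), there are straight elements $\gamma_1,\dots,\gamma_r \in \Lambda$ such that the sets $\gamma_iC$ are pairwise disjoint and their union is a proper subset of $X_{e_0}$. None of these choices involves $\tau$. We now define $\tau$ by
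\[
\tau_{e_0}=e_0\,\tau\, e_0^{-1}=\prod_{i=1}^{r}\gamma_i\,a_i\,\gamma_i^{-1}.
\]
Then $\tau \in L$ has order three and is supported in $X_1$, as required. Let $\rho$ and $H$ be the resulting homomorphism and its image. The map $\rho$ is injective on $M$ by Proposition~\ref{prop:hom}.

We check the hypotheses of Proposition~\ref{prop:generation}. By Proposition~\ref{prop:image}, the group $H$ is flexible, $\rho(u^n)$ agrees with $\tau_{e_0}$ on $X_{e_0}$, and there are $k_i \in H$ that agree with $\gamma_i$ on $C$. Hence $k_i^{-1}\rho(u^n)k_i$ agrees with $a_i$ on $C$, which gives (i). The element $\rho(u^n)$ is nontrivial and fixes $X_{e_0} \setminus \bigcup_i \gamma_iC$ pointwise, which gives (ii).

For (iii), note that $T(1,s)$ agrees locally with elements of $L$ on the union of the sets $X_g$ for separating $g$, and also on the interior of the complement of this union. Together these form a dense open set. The homeomorphisms that agree locally with elements of $L$ on a dense open set form a group, so this group contains $H$.

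Proposition~\ref{prop:generation} now gives $\full{H}' \leq H$. Since $\Gamma$ is perfect, $H=H' \leq \full{H}'$. Therefore,
\[
\rho(\Gamma)=\full{H}'.
\]
This group is infinite and simple by Theorem~\ref{thm:simple}, vigorous by Lemma~\ref{lem:full}(iii), and finitely presented by Proposition~\ref{prop:contract}.

Finally, Proposition~\ref{prop:generation} also gives $L_U' \leq H$ for some nonempty clopen set $U$. Choose an $L$-embedding $f\colon X \to U$. Letting $\gamma \in \Lambda$ act as $f\gamma f^{-1}$ on $f(X)$, and trivially elsewhere, embeds $\Lambda$ in $L_U$. Since $\Lambda$ is perfect, the image lies in $L_U' \leq H$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:residual}]
In the setting of Theorem~\ref{thm:residual}, apply Theorem~\ref{thm:olshanskii}(ii) to $M$ and the suitable subgroups $H_1,\dots,H_k,\Gamma'$. The resulting quotient is perfect, and by Theorem~\ref{thm:olshanskii}(i) it is hyperbolic relative to an infinite cyclic subgroup. Applying Theorem~\ref{thm:technical} to this quotient proves Theorem~\ref{thm:residual}.

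Every nonelementary hyperbolic group has a largest finite normal subgroup, and the quotient by it satisfies the hypotheses of Theorem~\ref{thm:residual}. This proves Theorem~\ref{thm:main}, since finitely generated simple vigorous groups are $\frac32$-generated \cite{BDHH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
We may assume that $\Gamma$ has no nontrivial finite normal subgroup. The free product $\Gamma * \Gamma_0$ is hyperbolic relative to $\Gamma_0$, and $\Gamma$ is malnormal in it. So the elements of $\Gamma'$ given by Theorem~\ref{thm:olshanskii}(i) show that $\Gamma'$ is a suitable subgroup of $\Gamma * \Gamma_0$ in the sense of \cite{OsinSmall}.

By \cite[Theorem~2.4 and Lemma~2.3]{OsinSmall}, there is a nonelementary quotient $\Gamma_1$ of $\Gamma * \Gamma_0$ with the following properties: $\Gamma'$ maps onto $\Gamma_1$; the group $\Gamma_0$ embeds in $\Gamma_1$, which is hyperbolic relative to it; and $\Gamma_1$ has an element $u$ of infinite order, not conjugate into $\Gamma_0$, that generates a maximal virtually cyclic subgroup.

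Thus $\Gamma_1$ is a perfect quotient of $\Gamma$, and it is hyperbolic because $\Gamma_0$ is \cite[Corollary~2.41]{OsinMemoir}. By \cite[Corollary~1.7]{OsinElementary}, it is hyperbolic relative to $\langle u \rangle$, and also relative to $\{\Gamma_0,\langle u \rangle\}$. The filling theorem \cite[Theorem~1.1]{OsinFilling}, applied to the second structure, shows that $\Gamma_0$ embeds in $\Gamma_1/\ncl{u^n}$ for all large $n$. Now apply Theorem~\ref{thm:technical} to $\Gamma_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), we may assume that none of the groups has a nontrivial finite normal subgroup. Each is then a suitable subgroup of their free product, to which we apply Theorem~\ref{thm:residual}. For (ii), a noncommuting pair in a torsion-free hyperbolic group generates a suitable subgroup. For (iii), take $M$ to be a large ball in the Cayley graph.
\end{proof}

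\section{Questions}\label{s:questions}

The simple group in Theorem~\ref{thm:main} is built from the hyperbolic group, whereas in Everitt's theorem the targets are fixed in advance. Property~(T) rules out $V$ as a universal target. However, Fournier-Facio, Sauer and Schesler \cite{FSS} have shown that the Brin--Thompson group $mV$ has property~(T) for large $m$, so this obstruction disappears there.

\begin{myquestion}
Does every nonelementary hyperbolic group map onto $mV$ for some $m$? Is there a single infinite finitely presented simple group that is a quotient of all of them?
\end{myquestion}

\begin{myquestion}
Which hyperbolic groups map onto $V$?
\end{myquestion}

Theorem~\ref{thm:main} does not extend to all finitely presented relatively hyperbolic groups. Miller \cite{Miller} constructed a nontrivial finitely presented group all of whose nontrivial quotients have unsolvable word problem. The free product of two copies of this group has no finitely presented simple quotient, because such a quotient would have solvable word problem. Other groups of geometric origin remain to be considered.

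\begin{myquestion}
Do the mapping class groups of closed surfaces of large genus, or the groups $\mathrm{Aut}(F_k)$ for large $k$, have infinite finitely presented simple quotients?
\end{myquestion}

Finally, all the quotients constructed here contain every finite group.

\begin{myquestion}
Does every nonelementary torsion-free hyperbolic group have a torsion-free finitely presented simple quotient?
\end{myquestion}

\begin{thebibliography}{99}\small

\bibitem{BBMZ} J.~Belk, C.~Bleak, F.~Matucci and M.~C.~B.~Zaremsky, \emph{Hyperbolic groups satisfy the Boone--Higman conjecture}, Duke Math. J., arXiv:2309.06224.

\bibitem{BDHH} C.~Bleak, C.~Donoven, S.~Harper and J.~Hyde, \emph{Generating simple vigorous groups}, preprint, arXiv:2607.21754.

\bibitem{BEH} C.~Bleak, L.~Elliott and J.~Hyde, \emph{Sufficient conditions for a group of homeomorphisms of the Cantor set to be $2$-generated}, J. Inst. Math. Jussieu \textbf{23} (2024).

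\bibitem{BHMS} M.~R.~Bridson, J.~Howie, C.~F.~Miller III and H.~Short, \emph{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. \textbf{135} (2013), 891--933.

\bibitem{Brown} K.~S.~Brown, \emph{Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra \textbf{32} (1984), 1--10.

\bibitem{CIOS} I.~Chifan, A.~Ioana, D.~Osin and B.~Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: $W^*$-superrigidity}, Ann. of Math. \textbf{198} (2023), 1261--1303.

\bibitem{CP} M.~Coornaert and A.~Papadopoulos, \emph{Horofunctions and symbolic dynamics on Gromov hyperbolic groups}, Glasg. Math. J. \textbf{43} (2001), 425--456.

\bibitem{CGP} Y.~de Cornulier, L.~Guyot and W.~Pitsch, \emph{On the isolated points in the space of groups}, J. Algebra \textbf{307} (2007), 254--277.

\bibitem{DH} C.~Donoven and S.~Harper, \emph{Infinite $\frac32$-generated groups}, Bull. Lond. Math. Soc. \textbf{52} (2020), 657--673.

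\bibitem{Everitt} B.~Everitt, \emph{Alternating quotients of Fuchsian groups}, J. Algebra \textbf{223} (2000), 457--476.

\bibitem{Farley} D.~S.~Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003), 2409--2414.

\bibitem{FSS} F.~Fournier-Facio, R.~Sauer and E.~Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, preprint, arXiv:2610.09524.

\bibitem{KW} I.~Kapovich and D.~T.~Wise, \emph{The equivalence of some residual properties of word-hyperbolic groups}, J. Algebra \textbf{223} (2000), 562--583.

\bibitem{Miller} C.~F.~Miller III, \emph{The word problem in quotients of a group}, in Aspects of Effective Algebra (Clayton, 1979), 1981, 246--250.

\bibitem{Minasyan} A.~Minasyan, \emph{On residualizing homomorphisms preserving quasiconvexity}, Comm. Algebra \textbf{33} (2005), 2423--2463.

\bibitem{Olshanskii} A.~Yu.~Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. \textbf{3} (1993), 365--409.

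\bibitem{OpenAI} OpenAI, \emph{Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, 2026.

\bibitem{OsinMemoir} D.~V.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.

\bibitem{OsinElementary} D.~V.~Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. \textbf{16} (2006), 99--118.

\bibitem{OsinFilling} D.~V.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007), 295--326.

\bibitem{OsinSmall} D.~V.~Osin, \emph{Small cancellations over relatively hyperbolic groups and embedding theorems}, Ann. of Math. \textbf{172} (2010), 1--39.

\bibitem{Parry} W.~Parry, \emph{Symbolic dynamics and transformations of the unit interval}, Trans. Amer. Math. Soc. \textbf{122} (1966), 368--378.

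\bibitem{nonsofic} \emph{An example of a non-sofic hyperbolic group}, preprint, arXiv:2610.24836.

\end{thebibliography}

\end{document}
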